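\documentclass[10pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\calP}{{\cal P}}
\newcommand{\tP}{\tilde{\cal P}}
\newcommand{\calM}{{\cal M}}
\newcommand{\calG}{{\cal G}}
\newcommand{\calE}{{\cal E}}
\newcommand{\calB}{{\cal B}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\amin}{\alpha_{\min}}
\newcommand{\bl}{\bar{\lambda}}
\newcommand{\htau}{\hat{\tau}}
\newcommand{\hd}{\hat{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Collapse of point vortices at the extremal parameter of the mean field theory associated with probability measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
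\maketitle

\begin{abstract}
We study the Gibbs ensemble of $N$ point vortices with prescribed intensities at the negative temperature where the associated Trudinger-Moser functional is extremal. For a class of one-sided distributions which includes identical vortices, we find the limit law of the collapse under a nondegeneracy condition. The vortices form a single bubble, whose radius is polynomially small in $N$ and fluctuates according to a Gamma law. The finitely many vortices that stay outside form a mixed Poisson process. Below the extremal parameter we justify the mean field limit for every distribution of intensities. The proof rests on $N$-body versions of the improved Trudinger-Moser inequality, the Y.Y. Li estimate and the Pohozaev identity.
\end{abstract}

\section{Introduction}

In this paper we determine what a system of many point vortices does at the extremal parameter of its mean field theory. Let $\Omega$ be either a closed connected Riemannian surface or a bounded smooth domain in $\R^2$. Let $\calP$ be a Borel probability measure on $I=[-1,1]$, the distribution of the intensities. The mean field equation, obtained formally by Onsager (see \cite{es06}) and by Sawada and Suzuki \cite{ss08}, reads
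\begin{equation}
-\Delta v=\lambda\int_I\alpha\left(\frac{e^{\alpha v}}{\int_\Omega e^{\alpha v}}-\frac1{|\Omega|}\right)\calP(d\alpha),\quad v\in E.
\label{eq:mf}
\end{equation}
On a closed surface, $E$ consists of the $H^1$ functions of mean zero. On a domain, $E=H^1_0(\Omega)$ and the term $1/|\Omega|$ is dropped.

Solutions of \eqref{eq:mf} are the critical points of
\[
J_\lambda(v)=\frac12\int_\Omega|\nabla v|^2-\lambda\int_I\log\left(\int_\Omega e^{\alpha v}\right)\calP(d\alpha).
\]
By Ricciardi and Suzuki \cite{rs14}, the threshold for $\inf_EJ_\lambda>-\infty$ is
\[
\bl=\inf\left\{\frac{8\pi\calP(K)}{\left(\int_K\alpha\,\calP(d\alpha)\right)^2}\ \Big|\ K\subset[0,1]\mbox{ or }K\subset[-1,0]\right\}.
\]
Boundedness at $\lambda=\bl$ holds for finite sums of Dirac measures \cite{sw05}. For general one-sided $\calP$ it was studied by Suzuki, Takahashi and Zhang \cite{stz14}, through a blowup analysis under residual vanishing. Suzuki and Toyota \cite{st26} complete that argument when $|\alpha|>1/2$ on $\supp\calP$.

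The value $\bl$ matters because the vortices are expected to collapse there. This is a question about Onsager's particle system \cite{onsager}. For each $N$, take intensities $\alpha_1,\dots,\alpha_N\in\supp\calP$, which may depend on $N$, such that $\frac1N\sum\delta_{\alpha_i}\to\calP$. With $G$ the Green function of $-\Delta$ on $E$, the Gibbs measure on configurations $X=(x_1,\dots,x_N)\in\Omega^N$ is
\begin{equation}
\PP_N(dX)=\frac1{Z_N}\exp\Big(\frac{\lambda_N}N\sum_{i<j}\alpha_i\alpha_jG(x_i,x_j)\Big)dX.
\label{eq:gibbs}
\end{equation}

For $\calP=\delta_1$ we have $\bl=8\pi$. The limit $N\to\infty$ at fixed $\lambda<8\pi$ is then due to Caglioti, Lions, Marchioro and Pulvirenti \cite{clmp92} and to Kiessling \cite{k93}. The subsequent limit $\lambda\uparrow8\pi$ is described in \cite{clmp92,clmp95,ccl03,bl14}. Further results at fixed temperature concern two signs \cite{bg99}, random intensities \cite{neri}, large deviations \cite{berman}, and partition functions and fluctuations \cite{dgr26,grotto}. In the opposite regime, Andreasson and Svensson \cite{as25} fix $N$ and identify, on the sphere, which vortices collide as the temperature reaches the value where $Z_N$ diverges. In both regimes the collapsed cluster is a point. To our knowledge, its size and its law have not been found before, even for identical vortices in a disc.

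We treat the joint limit. Put $\bar\alpha=\int\alpha\,\calP(d\alpha)$ and $\amin=\min\supp\calP$. Our basic assumption is
\begin{equation}
\amin>\frac{\bar\alpha}2>0,\qquad
\Big(\int_K\alpha\,\calP(d\alpha)\Big)^2<\bar\alpha^2\,\calP(K)\quad\mbox{if }0<\calP(K)<1.
\label{eq:H}
\end{equation}
It gives $\bl=8\pi/\bar\alpha^2$ and says that no proper part of the vortices can collapse alone, so it is an explicit form of residual vanishing. It holds whenever $\amin>1/2$. The critical window is defined by
\begin{equation}
s_N\equiv N-1-\frac{\lambda_N}{8\pi N}\sum_{i\neq j}\alpha_i\alpha_j\ \longrightarrow\ s\in(0,\infty).
\label{eq:window}
\end{equation}
If $s_N\le0$ then $Z_N=+\infty$. For example, with $\bar\alpha_N=\frac1N\sum\alpha_i$,
\[
\lambda_N=\frac{8\pi}{\bar\alpha_N^2}\Big(1-\frac{s_0}N\Big)\quad\mbox{gives}\quad s=s_0+\frac1{\bar\alpha^2}\int_I(\alpha-\bar\alpha)^2\calP(d\alpha).
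\]
Thus, unless the vortices are identical, the extremal value $s_0=0$ lies inside the window.

To state the result we need a profile, a geometric constant and a scale. Put
\[
a_i=\alpha_i\sqrt{\lambda_N/8\pi},\qquad m_i=4a_i,\qquad m=4\amin/\bar\alpha\in(2,4],
\]
and let $\tP=\lim\frac1N\sum\delta_{a_i}$. In the window, $\tP$ is the law of $\alpha/\bar\alpha$. Consider measures $\mu=\rho_a(y)\,dy\,\tP(da)$, where the $\rho_a$ are probability densities on $\R^2$, such that $\log\rho_a(y)$ and $\ell(y)=\log(1+|y|)$ are $\mu$-integrable. Set
\[
F_0(\mu)=\int\log\rho_a\,d\mu+2\iint\log|y-y'|\,\omega(y)\omega(y')\,dydy',\quad\omega=\int a\rho_a\,\tP(da).
\]
We shall see that $F_0$ has a minimizer, unique up to translations and dilations. We fix the one, $\mu_*$, which is radial and satisfies
\begin{equation}
\rho_a=\frac{e^{4aU}}{\int_{\R^2}e^{4aU}},\qquad U=-\log|\cdot|*\omega_*,\qquad U(0)=0.
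\label{eq:bubble}
\end{equation}
For identical vortices $U=-\frac12\log(1+|y|^2)$, see \cite{cl92}.

Next, let $d$ be the geodesic or Euclidean distance, and put
\[
g=2\pi G,\quad h=g+\log d,\quad R(x)=h(x,x),\quad R_*=\max R,\quad\calM=\{R=R_*\}.
\]
For a maximum point $p\in\calM$ of the Robin function, let
\[
\Psi_p=e^{m(g(\cdot,p)-R_*)},\qquad D_\eps(p)=\int_{\Omega\setminus B(p,\eps)}\Psi_p\,dx-\frac{2\pi}{m-2}\,\eps^{2-m}.
\]
Finally, put
\[
\tau_N(r)=\Big(\int_{\R^2}e^{mU}\Big)^{-1}\sum_{i=1}^Nr^{m_i-2}.
\]
There are three cases:
\begin{itemize}
\item[(A)] $\calP$ is not a Dirac measure, that is, $m<4$;
\item[(B)] $\calP$ is a Dirac measure and $\Omega$ is a planar domain;
\item[(C)] $\calP$ is a Dirac measure and $\Omega$ is a closed surface.
\end{itemize}
In cases (A) and (B) we set $D=\lim_{\eps\downarrow0}D_\eps$ and $\htau_N=\tau_N$. In case (C) we set $D=\lim_{\eps\downarrow0}D_\eps/|\log\eps|$ and $\htau_N(r)=|\log r|\,\tau_N(r)$. The limits exist by \eqref{eq:QD} below. In case (B), $D$ is the constant of Chang, Chen and Lin \cite{ccl03}. In case (C), expansion in normal coordinates gives $D=\pi(4\pi/|\Omega|-K_\Omega)$, with $K_\Omega$ the Gauss curvature. This is a multiple of the quantity of Ding, Jost, Li and Wang \cite{djlw}.

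The normalized energy of a configuration is
\[
T=\frac1{N^2}\sum_{i\ne j}a_ia_j\,g(x_i,x_j).
\]
On a surface, $x-\xi$ means a shortest vector in $\exp_\xi^{-1}(x)$, and $\xi+y$ means $\exp_\xi y$. Our main result is the following.

\begin{thm}\label{thm:main}
Assume \eqref{eq:H}, \eqref{eq:window} and
\begin{equation}
J_{\bl}\mbox{ has no minimizer},\qquad D<0\mbox{ on }\calM.
\label{eq:first}
\end{equation}
Then $Z_N<\infty$ for large $N$, and there are functions $\xi_N\in\Omega$, $p_N\in\calM$, $r_N>0$ of the configuration with the following properties under $\PP_N$.

{\rm (i)} In probability, $r_N\to0$, $d(\xi_N,p_N)\to0$, and
\[
\frac1N\sum_i\delta_{(a_i,\,(x_i-\xi_N)/r_N)}\to\mu_*,\qquad T+\log r_N\to R_*+\int_{\R^2}U\omega_*.
\]

{\rm (ii)} The variable $\gamma_N=|D(p_N)|\,\htau_N(r_N)$ is asymptotically independent of $p_N$, and its law converges to the Gamma law
\[
\frac1{\Gamma(\kappa_0)}\,\gamma^{\kappa_0-1}e^{-\gamma}d\gamma,\qquad\kappa_0=\frac{2s}{m-2}.
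\]

{\rm (iii)} Given $(p_N,\gamma_N)$, the vortices away from $p_N$ have asymptotically the weakest intensity and form a Poisson process of density $\tau_N(r_N)\Psi_{p_N}$. Precisely,
\[
\EE\Big[\Theta(p_N,\gamma_N)\Big(e^{-\sum_ik(a_i,x_i,p_N)}-e^{-\tau_N(r_N)\int_\Omega(1-e^{-k(m/4,x,p_N)})\Psi_{p_N}dx}\Big)\Big]\to0
\]
for every bounded continuous $\Theta$ and every continuous $k\ge0$ on $\R\times\bar\Omega\times\calM$ which vanishes near $\{x=p\}$.
\end{thm}

In particular $r_N=N^{-1/(m-2)+o(1)}$, so the exponent is set by the weakest vortices. The radius does not concentrate, and the energy has fluctuations of order one, given by $-\frac1{m-2}\log(\gamma_N/|D(p_N)|)$. Part (iii) is the microscopic form of residual vanishing: the residual consists of $O(1)$ vortices. In case (C) it is empty.

On a domain one may add the self-energy of the vortices to the Hamiltonian. This multiplies the weight by $\exp(\frac2N\sum a_i^2R(x_i))$, which is bounded and, by (i) and (iii), tends to a positive constant in probability. The theorem is therefore unchanged.

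Condition \eqref{eq:first} can be checked in the classical geometries.

\begin{pro}\label{pro:examples}
Under \eqref{eq:H}, condition \eqref{eq:first} holds in each of the following cases:
\begin{itemize}
\item[\rm (i)] $\Omega$ is a disc;
\item[\rm (ii)] $\Omega$ is a round sphere and $\calP$ is not a Dirac measure;
\item[\rm (iii)] $\Omega$ is diffeomorphic to a sphere, $\calP=\delta_1$, and $K_\Omega>4\pi/|\Omega|$ on $\calM$;
\item[\rm (iv)] {\rm(\cite{ccl03,bl14})} $\Omega$ is a planar domain, $\calP=\delta_1$, and $D(p)<0$ for some $p\in\calM$. In this case $\calM=\{p\}$.
\end{itemize}
\end{pro}

For identical vortices in the plane we obtain the following statement.

\begin{thm}\label{thm:classical}
Let $\Omega$ be a planar domain, $\calP=\delta_1$, and $\lambda_N=8\pi(1-s/N)$ with $s>0$. Suppose that $D(p)<0$ at a point $p\in\calM$. Then the vortices form one Liouville bubble near $p$, and $|D(p)|Nr_N^2/\pi$ converges to the Gamma law with parameter $s$. The number $n_N$ of vortices outside $B(p,t)$ has a negative binomial limit:
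\[
\EE\,z^{n_N}\to\Big(1+\frac{1-z}{|D(p)|}\int_{\Omega\setminus B(p,t)}\Psi_p\Big)^{-s},\qquad0\le z\le1.
\]
In the unit disc, $\PP_N(\max_i|x_i|\le t)\to t^{2s}$ for $0<t<1$.
\end{thm}

The first step of the proof also identifies $\bl$ as the exact threshold of the mean field limit, for intensities of arbitrary signs. Let $L_N=\frac1N\sum\delta_{(\alpha_i,x_i)}$ and $\mu_v=(e^{\alpha v}/\int_\Omega e^{\alpha v})\,dx\,\calP(d\alpha)$.

\begin{thm}\label{thm:mf}
{\rm (i)} Let $\calP$ be arbitrary and $\lambda_N\to\lambda>0$. If $\lambda>\bl$, then $Z_N=+\infty$ for large $N$. If $\lambda<\bl$, then
\begin{equation}
\lim_{N\to\infty}\frac1N\log Z_N=-\frac1\lambda\inf_EJ_\lambda\in\R,
\label{eq:free}
\end{equation}
and $L_N$ approaches the set $\{\mu_v\mid v\mbox{ minimizes }J_\lambda\}$ weakly, in probability.

{\rm (ii)} Under \eqref{eq:H} and \eqref{eq:window}, formula \eqref{eq:free} holds with $\lambda=\bl$, and
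\begin{equation}
\inf_EJ_{\bl}\le\bl\,(\min F_0-2R_*).
\label{eq:level}
\end{equation}
If this inequality is strict, then $L_N$ behaves as in {\rm (i)}.
\end{thm}

In case (B), inequality \eqref{eq:level} is strict exactly when $D>0$ on $\calM$ \cite{ccl03,bl14}. Hence Theorems \ref{thm:classical} and \ref{thm:mf} cover all smooth domains except those with $D(p)=0$. In general we do not treat the zeros of $D$, the case where a minimizer exists and equality holds in \eqref{eq:level}, or the window for measures violating \eqref{eq:H}.

We now outline the proof of Theorem \ref{thm:main}. Write $y_i=(x_i-\xi_N)/r_N$ and $d_{ij}=d(x_i,x_j)$. We call $(X_N,\xi_N,r_N)$ a \emph{simple blowup sequence} if
\begin{align}
&r_N\to0,\qquad\log r_N=o(N),\qquad R(\xi_N)\to R_*,\label{eq:S1}\\
&\frac1N\sum_i\delta_{(a_i,y_i)}\to\mu_*,\qquad\frac1N\sum_i\ell(y_i)\to\int\ell\,d\mu_*,\label{eq:S2}\\
&\frac1{N^2}\sum_{i\ne j}\log^+\frac{r_N}{d_{ij}}\to\iint\log^+\frac1{|y-y'|}\,d\mu_*d\mu_*.\label{eq:S3}
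\end{align}
Once a center and a scale are fixed, the critical weight behaves like a subcritical one. This is an $N$-body counterpart of the scale invariant improved inequalities of Malchiodi and Ruiz \cite{mr11}, and it leads to the next result.

\begin{pro}\label{pro:simple}
Assume \eqref{eq:H}, \eqref{eq:window}, and that $J_{\bl}$ has no minimizer. Then for large $N$ there are Borel functions $\xi_N$, $r_N$ and sets $\calG_N\subset\Omega^N$ with $\PP_N(\calG_N)\ge1-N^{-2}$, such that every sequence $X_N\in\calG_N$ is a simple blowup sequence.
\end{pro}

This does not determine $r_N$, since all scales $e^{-o(N)}$ that tend to zero have the same free energy to leading order. To find $r_N$ we use the conditional density of $x_i$ given the other vortices,
\[
\varpi_i=\frac{e^{m_iu_i}}{\int_\Omega e^{m_iu_i}},\qquad u_i(x)=\frac1N\sum_{j\ne i}a_j\,g(x,x_j).
\]
It obeys an integral estimate which takes the place of the pointwise estimates of \cite{yyl99,stz14}.

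\begin{pro}\label{pro:li}
Assume \eqref{eq:H} and \eqref{eq:window}. Along a simple blowup sequence with $\xi_N\to p$ we have, for large $N$ and all $i$,
\begin{equation}
\int_{\Omega\setminus B(\xi_N,t)}\varpi_i\le C\Big(\frac{r_N}t\Big)^{m_i-2},\qquad t>0.
\label{eq:tail}
\end{equation}
Moreover, for fixed $t>0$ and uniformly in $i$,
\begin{equation}
r_N^{2-m_i}\varpi_i-\frac{e^{m_i(g(\cdot,p)-R_*)}}{\int_{\R^2}e^{m_iU}}\to0\quad\mbox{in }L^1(\Omega\setminus B(p,t)).
\label{eq:outer}
\end{equation}
\end{pro}

We then integrate by parts in $\Omega^N$ along the dilation about the center of vorticity. For solutions of the mean field equation, the Pohozaev identity underlies the sharp estimates of $\lambda-8\pi$ in \cite{cl02,ccl03}. Here it yields
\[
\EE\big[\big(2s+(m-2)D\,\htau_N(r_N)\big)\phi(\theta)-\phi'(\theta)\big]\to0
\]
for test functions $\phi$, where $\theta$ is $-\log r_N$, suitably centered. This equation characterizes the Gamma law. Its use, together with the resampling of one particle, is in the spirit of Stein's method, see \cite{chatterjee}. We need neither a central limit theorem nor an expansion of $Z_N$.

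The paper has five sections and two appendices. Section \ref{sec:pre} contains the basic integral inequalities. Theorem \ref{thm:mf} and Proposition \ref{pro:simple} are proved in Section \ref{sec:ld}, and Proposition \ref{pro:li} in Section \ref{sec:li}. Section \ref{sec:main} completes the proof of Theorems \ref{thm:main} and \ref{thm:classical}. The appendices treat the limit problem and Proposition \ref{pro:examples}.

\section{Preliminaries}\label{sec:pre}

Throughout, $\lambda_N\to\lambda>0$, $N$ is large, and $C$ denotes constants independent of $N$. We ignore configurations with coinciding points. We label intensities by $a=\alpha\sqrt{\lambda/8\pi}$ and fix $a_*\ge1$ with $|a_i|\le a_*$. The weight in \eqref{eq:gibbs} is $W=e^{2NT}$. Under \eqref{eq:H} and \eqref{eq:window}, which we call the \emph{critical case}, we have $\lambda=\bl$ and
\begin{equation}
\frac1N\sum_{i\ne j}a_ia_j=N-1-s_N,\quad\frac1N\sum_ia_i=1+O(N^{-1}),\quad\min_im_i\to m.
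\label{eq:sums}
\end{equation}
The function $h:\bar\Omega\times\bar\Omega\to[-\infty,\infty)$ is continuous, and it is finite except at the points $(x,x)$ with $x\in\partial\Omega$. Also,
\begin{equation}
-C\le g\le-\log d+C.
\label{eq:green}
\end{equation}

For $\mu=\rho_a(x)\,dx\,\tP(da)$ with probability densities $\rho_a$, let $H(\mu)=\int\log\rho_a\,d\mu$. We put $H(\mu)=+\infty$ if there are no such densities. If $\mu$ lives on $\Omega$ and $H(\mu)<\infty$, we set
\[
F(\mu)=H(\mu)-2\iint aa'g(x,x')\,d\mu\,d\mu.
\]
The first part of the next lemma is the duality used in \cite{rs14}.

\begin{lem}\label{lem:dual}
We have $\inf F=\lambda^{-1}\inf J_\lambda$, and the minimizers of $F$ are the measures $\mu_v$ with $v$ minimizing $J_\lambda$. Moreover, $\liminf\frac1N\log Z_N\ge-\inf F$.
\end{lem}

\begin{proof}
Consider $H(\mu)-\int\alpha v\,d\mu+\frac1{2\lambda}\int|\nabla v|^2$, which is well defined since $L\log L\subset E'$. Its minimum over $v$ is $F(\mu)$. Its minimum over $\mu$ is $J_\lambda(v)/\lambda$, attained only at $\mu_v$. This proves the first assertion.

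For $v\in E\cap C^\infty(\bar\Omega)$, Jensen's inequality with respect to the product of the densities $e^{\alpha_iv}/\int e^{\alpha_iv}$ gives
\[
\tfrac1N\log Z_N\ge-F(\mu_v)+o(1)\ge-J_\lambda(v)/\lambda+o(1).
\]
Such $v$ are dense in $E$, and $J_\lambda$ is continuous.
\end{proof}

The following lemma is proved in Appendix \ref{app:bubble}. The existence of a minimizer of $F_0$ will be obtained in Section \ref{sec:ld}.

\begin{lem}\label{lem:bubble}
In the critical case, $\inf F\le\inf F_0-2R_*$. After a translation and a dilation, any minimizer of $F_0$ is radial and satisfies \eqref{eq:bubble}, with $U=-(1+o(1))\log|y|$ at infinity. There is at most one minimizer normalized in this way.
\end{lem}

\begin{lem}\label{lem:subsets}
If $\lambda<\bl$, there is $\eps>0$ such that
\begin{equation}
\frac1N\sum_{i,j\in S}(a_ia_j)^+\le(1-\eps)|S|
\label{eq:subsets}
\end{equation}
for all $S\subset\{1,\dots,N\}$. In the critical case the left-hand side is at most $(1+o(1))|S|$, and for each $\delta>0$ there is $\eps>0$ such that \eqref{eq:subsets} holds when $|S|\le(1-\delta)N$.
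\end{lem}

\begin{proof}
Let $a^\sharp$ be the non-increasing rearrangement on $(0,1)$ of $a^+$ with respect to $\tP$, and let $\psi(t)=\int_0^ta^\sharp$. Define $\psi_N$ in the same way from $\frac1N\sum\delta_{a_i}$. Then $\sum_Sa_i^+\le N\psi_N(|S|/N)$. Since $\psi_N\to\psi$ uniformly and $\psi_N(t)\le a_*t$, we have $\psi_N^2/t\to\psi^2/t$ uniformly.

If $t$ is not interior to an interval on which $a^\sharp$ is constant, then $\psi(t)=\int_Ka^+d\tP$ for a set $K$ of measure $t$. Hence $\psi(t)^2\le(\lambda/\bl)t$. On an interval of constancy, $\psi^2$ is convex, strictly so if $a^\sharp>0$ (compare \cite[Section 3]{stz14}). So the inequality holds for all $t$, and under \eqref{eq:H} it is strict for $0<t<1$. The same argument applies to $a^-$, and we split $S$ according to the sign of $a_i$.
\end{proof}

If $\amin>1/2$, then $(\psi^2/t)'=\psi\,(2ta^\sharp-\psi)/t^2>0$. This gives \eqref{eq:H}, as claimed in the introduction.

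In the next two lemmas, $\hd$ is a constant multiple of $d$, and $\nu$ is a measure on $\Omega$ with
\begin{equation}
\nu(\Omega)\le C_0,\qquad\nu(\{\hd(\cdot,x)<t\})\le C_0t^2\quad(x\in\Omega,\ t>0).
\label{eq:nu}
\end{equation}
We put $n_i(t)=\frac1N\#\{j\ne i\mid\hd_{ij}<t\}$. For identical vortices, the classical bound on $Z_N$ \cite{clmp92,k93} compares the interaction with the attraction to one vortex. We use a fixed large number of randomly chosen vortices instead.

\begin{lem}\label{lem:star}
Let $\eps,\eta,t_0\in(0,1]$. For $N\ge N_0(\eps,\eta)$,
\[
\int\exp\Big((2-\eps)\sum_i\int_0^{t_0}\min\Big\{1,\frac{n_i(t)}\eta\Big\}\frac{dt}t\Big)d\nu^{\otimes N}\le(C_0+C_1t_0^2)^N,
\]
where $C_1=C_1(\eps,\eta,C_0)$.
\end{lem}

\begin{proof}
Let $q=2-\eps/2$ and choose $k$ with $q(1-(1-\eta)^k)>2-\eps$. Let $S$ be the set formed by $k$ independent uniformly distributed indices, and $x_S=\{x_j\}_{j\in S}$. For fixed $X$, the probability that $i\notin S$ and $\hd(x_i,x_S)<t$ is
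\begin{align*}
(1-\tfrac1N)^k-(1-\tfrac1N-n_i(t))^k&\ge(1-\tfrac1N)^k\big(1-(1-n_i(t))^k\big)\\
&\ge\frac{2-\eps}q\min\Big\{1,\frac{n_i(t)}\eta\Big\},
\end{align*}
by the concavity of $1-(1-n)^k$. We integrate against $dt/t$, sum over $i$, and apply Jensen's inequality. The integrand in the lemma is then at most the average over $S$ of
\[
\prod_{i\notin S}\max\big\{1,(t_0/\hd(x_i,x_S))^q\big\}.
\]
Given $x_S$, each factor has $\nu$-integral at most $C_0+2kC_0t_0^2/(2-q)$.
\end{proof}

\begin{lem}\label{lem:sub}
Let $0<\eps<1/2$, and let $A$ be a set of configurations satisfying
\begin{equation}
\frac1N\sum_{i,j\in S,\ \hd_{ij}<1}(a_ia_j)^+\le(1-\eps)|S|\quad\mbox{for all }S.
\label{eq:sub}
\end{equation}
Then $\int_Ae^{(1+\eps)\Sigma}d\nu^{\otimes N}\le C^N$, where $\Sigma=\frac2N\sum_{i\ne j}(a_ia_j)^+\log^+(1/\hd_{ij})$.
\end{lem}

\begin{proof}
Put $\eta=(1-\eps)/(2a_*^2)$. For $t\le1$, apply \eqref{eq:sub} to $S=\{i\mid n_i(t)\ge\eta\}$:
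\begin{align*}
\frac1N\sum_{i\ne j,\ \hd_{ij}<t}(a_ia_j)^+&\le(1-\eps)|S|+2a_*^2\sum_{i\notin S}n_i(t)\\
&=(1-\eps)\sum_i\min\{1,n_i(t)/\eta\}.
\end{align*}
Integrate against $dt/t$ and use Lemma \ref{lem:star}, noting that $2(1+\eps)(1-\eps)<2$.
\end{proof}

We shall also use the Brezis-Merle inequality \cite{bm91} in the following form, which is immediate from Jensen's inequality. If $\sigma\ge0$ is a measure of mass at most $1$, then
\begin{equation}
\int_{B(x_0,2t)}\exp\Big(\int\log^+\frac t{d(x,x')}\,\sigma(dx')\Big)dx\le Ct^2.
\label{eq:bm}
\end{equation}

\section{Proof of Theorem \ref{thm:mf} and Proposition \ref{pro:simple}}\label{sec:ld}

We first separate the center and the scale in the critical case. Fix small $\eps_0,\delta>0$ with $m(1-a_*\delta)>2+3\eps_0$. For $\xi\in\Omega$ and $0<r\le{\rm diam}\,\Omega$, put $\hd=d/r$, $y=(x-\xi)/r$, and
\[
\tilde L=\frac1N\sum_i\delta_{(a_i,y_i)},\qquad\Lambda=\frac1N\sum_i\ell(y_i),\qquad\nu=e^{-(2+\eps_0)\ell(y)}\frac{dx}{r^2}.
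\]
Then \eqref{eq:nu} holds uniformly in $(\xi,r)$. Define the rescaled measure
\[
\mathbb W_r=\exp\Big(\frac2N\sum_{i\ne j}a_ia_j\big(h(x_i,x_j)-\log\hd_{ij}\big)\Big)\prod_i\frac{dx_i}{r^2}.
\]
By \eqref{eq:sums}, $W\,dX=r^{2+2s_N}\mathbb W_r$.

Let $\Gamma(\xi,r)$ be the set of configurations such that
\begin{itemize}
\item $B(\xi,3r)$ contains at least $(1-\delta)N$ vortices, and
\item each open ball $B(x_i,r)$ contains fewer than $(1-\delta)N$ vortices.
\end{itemize}
Given $X$, let $\bar B(x^*,r^*)$ be a smallest closed ball centered at a vortex and containing at least $(1-\delta)N$ vortices. Then $X\in\Gamma(\xi,r)$ whenever $r^*/2\le r\le r^*$ and $\xi\in B(x^*,r)$. These pairs have measure at least $1/C$ with respect to $r^{-3}d\xi\,dr$. Since $\int r^{s_N-1}dr\le C$, every Borel set $A$ satisfies
\begin{equation}
\int_AW\,dX\le C\sup_{\xi,r}\ r^{s_N}\,\mathbb W_r(A\cap\Gamma(\xi,r)).
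\label{eq:cover}
\end{equation}

\begin{lem}\label{lem:improved}
There is $\eps>0$ such that, uniformly in $(\xi,r)$,
\[
\mathbb W_r\le C^Ne^{\Sigma-2\eps_0N\Lambda}\,\nu^{\otimes N}\ \mbox{ on }\Gamma(\xi,r),\qquad
\int_{\Gamma(\xi,r)}e^{(1+\eps)\Sigma}d\nu^{\otimes N}\le C^N.
\]
\end{lem}

\begin{proof}
If $|y_j|<3$, then $\log^+\hd_{ij}\ge\ell(y_i)-\log5$. Keeping only the pairs with exactly one point in $B(\xi,3r)$, we find
\[
\frac2N\sum_{i\ne j}a_ia_j\log^+\hd_{ij}\ge(2+3\eps_0)N\Lambda-CN.
\]
Since $h$ is bounded above, the first inequality follows.

For the second, we check \eqref{eq:sub}. If $|S|\le(1-\delta/2)N$, it follows from Lemma \ref{lem:subsets}. Otherwise each $i\in S$ has at least $\delta N/2$ partners $j\in S$ with $\hd_{ij}\ge1$. As $a_ia_j>1/4$, the left-hand side of \eqref{eq:sub} is then at most $(1+o(1)-\delta/8)|S|$.
\end{proof}

The next lemma is a concentration-compactness principle for sets of configurations.

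\begin{lem}\label{lem:cc}
Let $c\in\R$, and let $A_N\subset\Omega^N$ be Borel sets.

{\rm (i)} Let $\calP$ be arbitrary. Suppose that $\int_{A_N}W^{q}dX\le C^N$ for some $q>1$, and that $\limsup\frac1N\log\int_{A_N}W\,dX\ge-c$. Then along a subsequence there are $X_N\in A_N$ whose empirical measures converge to some $\mu$ with $F(\mu)\le c$.

{\rm (ii)} In the critical case, suppose that $A_N\subset\Gamma(\xi_N,r_N)$, where $r_N\to0$ and $\xi_N\to\xi\in\bar\Omega$, and that $\limsup\frac1N\log\mathbb W_{r_N}(A_N)\ge-c$. Then along a subsequence there are $X_N\in A_N$ such that $\tilde L\to\mu$ and $\Lambda\to\int\ell\,d\mu+\Delta$ with $\Delta\ge0$, the numbers $\log^+(1/\hd_{ij})$ are uniformly integrable over the pairs $i\ne j$, and
\[
F_0(\mu)-2R(\xi)+\eps_0\Delta\le c.
\]
\end{lem}

\begin{proof}
We prove (ii) in four steps.

{\it Step 1}. By Lemma \ref{lem:improved}, the part of $A_N$ where $\Lambda>\Lambda_1$ has weight at most $e^{-(c+1)N}$ if $\Lambda_1$ is large. We discard it. Then $(\tilde L,\Lambda)$ ranges in the compact set of pairs $(\mu,\Lambda)$ with $\int\ell\,d\mu\le\Lambda\le\Lambda_1$. By a finite covering argument, there is a pair $(\mu,\int\ell\,d\mu+\Delta)$ such that the lower bound persists when $A_N$ is restricted to any neighborhood of it. Shrinking the neighborhoods along a subsequence, we may assume that $(\tilde L,\Lambda)$ converges to this pair uniformly on $A_N$, and that
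\begin{equation}
\mathbb W_{r_N}(A_N)\ge e^{-N(c+o(1))}.
\label{eq:weight}
\end{equation}

{\it Step 2}. For a bounded continuous function $\phi(a,y)$, the arithmetic-geometric mean inequality gives
\[
\nu^{\otimes N}(A_N)\le e^{-N(\int\phi\,d\mu+o(1))}\Big(\frac1N\sum_i\int e^{\phi(a_i,y)}d\nu\Big)^N.
\]
The upper limit of the bracket is at most $\iint e^{\phi-(2+\eps_0)\ell}\,dy\,d\tP$. We optimize over $\phi$ by the Donsker-Varadhan formula \cite[Lemma 6.2.13]{dz} and obtain
\begin{equation}
\limsup\frac1N\log\nu^{\otimes N}(A_N)\le-H(\mu)-(2+\eps_0)\int\ell\,d\mu.
\label{eq:sanov}
\end{equation}
Lemma \ref{lem:improved} and H\"older's inequality show that
\begin{equation}
\mathbb W_{r_N}(A)\le C^N\nu^{\otimes N}(A)^{\eps/(1+\eps)},\qquad A\subset A_N.
\label{eq:holder}
\end{equation}
From \eqref{eq:weight}--\eqref{eq:holder} we get $H(\mu)<\infty$. In particular, the spatial marginal of $\mu$ has no atoms.

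{\it Step 3}. Given $\eta>0$, we can therefore choose $t>0$ so that $n_i(t)\le\eta$ on $A_N$ for all $i$ and large $N$, and so that $C_1(1,\eta,C_0)\,t^2\le1$. Put $\Sigma_t=N^{-2}\sum_{i\ne j}\log^+(t/\hd_{ij})$. Lemma \ref{lem:star} gives
\[
\int_{A_N}e^{N\Sigma_t/\eta}\,d\nu^{\otimes N}\le(C_0+1)^N.
\]
By Chebyshev's inequality and \eqref{eq:holder}, the set $A_N\cap\{\Sigma_t>\sqrt\eta\}$ has weight at most $e^{-(c+1)N}$ when $\eta$ is small. We discard these sets for a slowly growing number of values $\eta\downarrow0$. This preserves \eqref{eq:weight} and gives the uniform integrability for every sequence $X_N\in A_N$.

{\it Step 4}. Take any $X_N\in A_N$, and let $\omega$ be the vorticity of $\mu$. By Step 3, and since $h$ is upper semicontinuous and bounded above,
\[
\limsup\frac1{N^2}\sum_{i\ne j}a_ia_j\Big(h(x_i,x_j)+\log^+\frac1{\hd_{ij}}\Big)\le R(\xi)+\iint\log^+\frac1{|y-y'|}\,\omega\omega.
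\]
If $|y_j|\le M$ and $|y_i|>2M+1$, then $\log\hd_{ij}\ge\ell(y_i)-\log2$. We keep these pairs in both orders, together with the pairs lying in $\{|y|\le2M+1\}$. Letting $N\to\infty$ and then $M\to\infty$, we get
\[
\liminf\frac2{N^2}\sum_{i\ne j}a_ia_j\log^+\hd_{ij}\ge2\iint\log^+|y-y'|\,\omega\omega+m\Delta.
\]
Consequently, uniformly on $A_N$,
\begin{align*}
\frac1N\log\frac{d\mathbb W_{r_N}}{d\nu^{\otimes N}}\le{}&2R(\xi)-2\iint\log|y-y'|\,\omega\omega-m\Delta\\
&+(2+\eps_0)\Big(\int\ell\,d\mu+\Delta\Big)+o(1).
\end{align*}
Together with \eqref{eq:weight} and \eqref{eq:sanov}, this excludes $R(\xi)=-\infty$ and proves (ii).

For (i) we repeat the argument with $\hd=d$, $\nu=dx$, and the unscaled empirical measure on $\bar\Omega$, omitting $\ell$ and $\Lambda$. The analogue of \eqref{eq:holder} follows from the hypothesis. In Step 4, uniform integrability and \eqref{eq:green} give directly $T\to\iint aa'g\,d\mu d\mu$.
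\end{proof}

\noindent\underline{\it Proof of Theorem \ref{thm:mf}:} Suppose that $|S|\ge2$ and
\[
\frac1N\sum_{i,j\in S,\ i\ne j}a_ia_j\ge|S|-1.
\]
Consider configurations in which the vortices of $S$ lie in a fixed small ball, at mutual distances comparable to $2^{-k}$, while the others stay apart. By scaling, their weight is bounded below independently of $k$. Hence $Z_N=+\infty$. This applies to $S=\{1,\dots,N\}$ when $s_N\le0$. If $\lambda>\bl$, then up to a change of sign we have $\psi(t)^2>t$ for some $t\le\tP(a>0)$, and it applies to the $\lfloor tN\rfloor$ largest $a_i$.

Let $\lambda<\bl$. Lemmas \ref{lem:subsets} and \ref{lem:sub}, with \eqref{eq:green}, give $\int W^{1+\eps}\le C^N$. Lemma \ref{lem:cc} (i) with $A_N=\Omega^N$ shows that $\limsup\frac1N\log Z_N\le-\inf F$. With Lemma \ref{lem:dual}, this gives \eqref{eq:free} and the existence of a minimizer. Now take $c=\inf F$ in Lemma \ref{lem:cc} (i). It shows that the probability of $L_N$ staying at a fixed distance from the minimizers is exponentially small.

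In the critical case, \eqref{eq:cover} and Lemma \ref{lem:improved} give $Z_N\le C^N$. Suppose that $\limsup\frac1N\log\int_{A_N}W\ge-c$. By \eqref{eq:cover}, along a subsequence there are convergent $(\xi_N,r_N)$ with
\begin{equation}
r_N^{s_N}\,\mathbb W_{r_N}(A_N\cap\Gamma(\xi_N,r_N))\ge e^{-N(c+o(1))}.
\label{eq:select}
\end{equation}
If $\lim r_N>0$, then Lemma \ref{lem:cc} (i) applies to $A_N\cap\Gamma(\xi_N,r_N)$, by Lemma \ref{lem:improved}. If $r_N\to0$, then Lemma \ref{lem:cc} (ii) applies. In both cases $\inf F\le c$, where Lemma \ref{lem:bubble} is used in the second. Taking $A_N=\Omega^N$, we obtain \eqref{eq:free}.

If now $\limsup\frac1N\log\PP_N(A_N)=0$, we may take $c=\inf F$. Then some subsequence $X_N\in A_N$ satisfies one of the following:
\begin{itemize}
\item[(a)] the empirical measures converge to a minimizer of $F$;
\item[(b)] the conclusion of Lemma \ref{lem:cc} (ii) holds with $\mu$ a minimizer of $F_0$, $\xi\in\calM$ and $\Delta=0$. Moreover, $\inf F=\inf F_0-2R_*$ and $\log r_N=o(N)$.
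\end{itemize}
The last property holds because otherwise \eqref{eq:select} would allow some $c<\inf F$ in Lemma \ref{lem:cc} (ii).

In the unit disc, $h(x,x')=\log|1-x\bar x'|$ and $R_*=0$, so
\begin{equation}
F(\mu)=F_0(\mu)+2\sum_{n\ge1}\frac1n\Big|\int x^n\omega\,dx\Big|^2\ge F_0(\mu).
\label{eq:disc}
\end{equation}
By Lemma \ref{lem:bubble}, in the disc either alternative produces a minimizer of $F_0$. Thus $\mu_*$ exists. For general $\Omega$, inequality \eqref{eq:level} follows from Lemmas \ref{lem:dual} and \ref{lem:bubble}. If it is strict, then (b) is excluded, and we conclude as for $\lambda<\bl$. \qed

\medskip
\noindent\underline{\it Proof of Proposition \ref{pro:simple}:} Now (a) is excluded. In (b), $\mu$ is the image of $\mu_*$ under a map $y\mapsto y_0+c_0y$, and $\Delta=0$ means that the $\ell(y_i)$ are uniformly integrable. Replacing $(\xi_N,r_N)$ by $(\xi_N+r_Ny_0,c_0r_N)$, we get a simple blowup sequence. Further changes of size $o(r_N)$ do not affect this.

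Let $e_N(X)$ be the infimum, over a countable dense set of pairs $(\xi,r)$, of the sum of the errors in \eqref{eq:S1}--\eqref{eq:S3}, where weak convergence is measured by a metric. By the above, for each $\eta>0$ the probability $\PP_N(e_N\ge\eta)$ is exponentially small. Choose $\eta_N\to0$ so slowly that $\calG_N=\{e_N<\eta_N\}$ has probability at least $1-N^{-2}$. On $\calG_N$, let $(\xi_N,r_N)$ be the first pair with error less than $\eta_N$. Elsewhere take any fixed pair. \qed

\section{Proof of Proposition \ref{pro:li}}\label{sec:li}

Fix a simple blowup sequence with $\xi=\xi_N\to p$, and write $r=r_N$ and $d_i=d(x_i,\xi)$. By \eqref{eq:S2} and \eqref{eq:S3}, both $\ell(y_i)$ and $\log^+(r/d_{ij})$ are uniformly integrable. The fraction of vortices with $d_i>\sqrt r$ is therefore $o(1/|\log r|)$. Hence
\begin{equation}
\frac1N\sum_id_i=o\Big(\frac1{|\log r|}\Big),\qquad T=-\log r+R_*+\int U\omega_*+o(1).
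\label{eq:energy}
\end{equation}
For the second formula, the pairs containing such a vortex are negligible because $|g(x_i,x_j)|\le C+|\log r|+\log^+(r/d_{ij})$. For the other pairs $h=R_*+o(1)$, and we use \eqref{eq:sums} and $\log r=o(N)$.

Put $\Phi_i=e^{m_i(u_i-R_*)}$, so that $\varpi_i=\Phi_i/\int\Phi_i$. To obtain uniformity in $i$, it suffices to consider $i=i_N$ with $m_i\to m'\ge m$.

\begin{lem}\label{lem:regions}
The following limits hold, the second for any $t=t_N$ with $r\ll t\ll1$:
\begin{align}
r^{m_i}\Phi_i(\xi+ry)&\to e^{m'U(y)}&&\mbox{in }L^1_{loc}(\R^2),\label{eq:core}\\
t^{m_i}\Phi_i(\xi+ty)&\to|y|^{-m'}&&\mbox{in }L^1_{loc}(\R^2\setminus\{0\}),\label{eq:neck}\\
\Phi_i&\to e^{m'(g(\cdot,p)-R_*)}&&\mbox{in }L^1_{loc}(\bar\Omega\setminus\{p\}).\label{eq:far}
\end{align}
Moreover, for all $t\ge r$,
\begin{equation}
\int_{B(\xi,2t)\setminus B(\xi,t)}\Phi_i\le Ct^{2-m_i}.
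\label{eq:annulus}
\end{equation}
\end{lem}

\begin{proof}
Let $t=r$ or $r\ll t\ll1$. By \eqref{eq:sums} and \eqref{eq:S1}, locally uniformly in $y$,
\[
u_i(\xi+ty)-R_*+\log t=-\frac1N\sum_{j\ne i}a_j\log\frac{d(\xi+ty,x_j)}t+o(1).
\]
The vorticity rescaled by $t$ converges to $\omega_*$ or to $\delta_0$, respectively, and its logarithmic moment is uniformly integrable. So the right-hand side converges in $L^1_{loc}$ to $U$ or to $-\log|y|$. Around any point which is not an atom of the limit, a small ball carries vorticity less than $1/(2m_i)$. There the exponentials are bounded in $L^2$, by \eqref{eq:bm}. Vitali's theorem gives \eqref{eq:core} and \eqref{eq:neck}. The same argument without rescaling gives \eqref{eq:far}.

Choose $M$ so that the vorticity outside $B(\xi,Mr/2)$ is less than $1/m_i$. For $t\ge Mr$ and $x$ in the annulus, \eqref{eq:green} gives
\[
u_i(x)\le-\log t+C+\frac1N\sum_{j\ne i,\ d_j\ge t/2}a_j\log^+\frac t{d(x,x_j)}.
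\]
Then \eqref{eq:annulus} follows from \eqref{eq:bm}. For $r\le t\le Mr$ it follows from \eqref{eq:core}.
\end{proof}

\noindent\underline{\it Proof of Proposition \ref{pro:li}:} Since $m'>2$, we can sum \eqref{eq:annulus} over dyadic annuli. With \eqref{eq:core}, this gives
\begin{equation}
r^{m_i-2}\int_\Omega\Phi_i\to\int_{\R^2}e^{m'U}.
\label{eq:norm}
\end{equation}
Now \eqref{eq:tail} follows from \eqref{eq:annulus}, being trivial for $t\le r$, and \eqref{eq:outer} follows from \eqref{eq:far}. \qed

\medskip
We close the section by summing over $i$. For each $\eta>0$, a positive fraction of the $m_i$ is less than $m+\eta$. Thus
\begin{equation}
C_\eta^{-1}Nr^{m-2+\eta}\le\tau_N(r)\le CNr^{m-2-\eta},\qquad0<r\le1.
\label{eq:tau}
\end{equation}
As $r\to0$, the indices with $m_i>m+2\eta$ therefore contribute a vanishing fraction of $\tau_N(r)$. By \eqref{eq:outer}, every continuous $k(a,x)$ which vanishes for $x$ near $p$ satisfies
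\begin{equation}
\sum_i\int_\Omega k(a_i,x)\varpi_i=\tau_N(r)\Big(\int_\Omega k(\tfrac m4,x)\Psi_p+o(1)\Big).
\label{eq:vapor}
\end{equation}
We also need functions that vanish only to second order.

\begin{lem}\label{lem:moment}
Let $Q_N(a,x)\to Q(a,x)$ in $C^3([0,a_*]\times\bar\Omega)$. Suppose that $Q_N$ and $\nabla_xQ_N$ vanish at $x=\xi_N$, and in case (B) also $\Delta_xQ_N$. Then
\[
\frac1{\htau_N(r)}\sum_i\int_\Omega Q_N(a_i,x)\varpi_i\to
\begin{cases}
\displaystyle\lim_{\eps\downarrow0}\int_{\Omega\setminus B(p,\eps)}Q(\tfrac m4,x)\Psi_p&\mbox{in cases (A), (B)},\\[3mm]
\frac\pi2\Delta_xQ(1,p)&\mbox{in case (C)}.
\end{cases}
\]
\end{lem}

\begin{proof}
(A) Take $\eta$ with $m+2\eta<4$. By \eqref{eq:tail} and \eqref{eq:tau}, the indices with $m_i>m+2\eta$ contribute $O(Nr^{m-2+2\eta})=o(\tau_N(r))$. For each of the other indices, the ball $B(\xi,t)$ contributes $O(t^{4-m-2\eta}r^{m_i-2})$. Outside this ball we use \eqref{eq:outer}. We let $N\to\infty$, $t\to0$ and $\eta\to0$, in this order.

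In the other two cases all $m_i$ are equal, and $m_i=4+O(1/N)$. By \eqref{eq:norm}, it suffices to evaluate $\int Q_N\Phi_i$, uniformly in $i$.

(C) For fixed $M$, the regions $d(x,\xi)<Mr$ and $d(x,\xi)>1/M$ contribute $O(1)$. By \eqref{eq:neck}, each dyadic annulus between them contributes $\frac\pi2\Delta_xQ(1,p)\log2$, up to an error that is uniformly small for large $M$ and $N$. There are $(1+o(1))|\log r|/\log2$ such annuli.

(B) Put $w=x-\xi$ and $w_j=x_j-\xi$. We have $Q_N=Q^0(w)+O(|w|^3)$, where $Q^0$ is a harmonic quadratic form. Since $U$ is radial, \eqref{eq:core} shows that $\{|w|<Mr\}$ contributes $o(1)$. The region $\{|w|>t\}$ is covered by \eqref{eq:far}. In the remaining region $Mr<|w|<t$, with $t$ small, we write
\[
\Phi_i=\Phi^0(|w|)\,e^{m_ik(w)+O(|w|)},\qquad k(w)=\frac1N\sum_{j\ne i}a_j\,k_0\Big(\frac w{w_j}\Big),
\]
where $k_0(z)=\log\big(\max\{1,|z|\}/|z-1|\big)$. The term $O(|w|)$ comes from $h$, and the radial factor satisfies $\Phi^0\le C|w|^{-4}$. As $Q^0$ has mean zero on circles, \eqref{eq:annulus} bounds the contribution of this region by
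\[
Ct+C\int_{|w|>Mr}|e^{m_ik}-1|\frac{dw}{|w|^2}.
\]

Split $k=k'+k''$, where $k'$ collects the terms with $|w_j|\le\sqrt Mr$. Then $|k'|\le C\sqrt Mr/|w|$. The vorticity $\eta_M$ of the remaining terms is small for large $M$ and $N$, so by convexity
\[
e^{m_i|k''|}-1\le\frac{m_i}N\sum_{|w_j|>\sqrt Mr}a_j\big(e^{|k_0(w/w_j)|}-1\big).
\]
The measure $dz/|z|^2$ is invariant under rotations and dilations, and $e^{|k_0|}-1$ is integrable with respect to it. The contribution is thus $O(t+M^{-1/2}+\eta_M)$. We let $N\to\infty$, and then $M\to\infty$ and $t\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Take $\calG_N$, $\xi=\xi_N$ and $r=r_N$ from Proposition \ref{pro:simple}. Let $p_N$ be a point of $\calM$ nearest to $\xi$, chosen measurably. By compactness, the results of Section \ref{sec:li} hold uniformly on $\calG_N$, with $p=p_N$. This proves (i). Below, all pointwise error terms are uniform on $\calG_N$. We write $\EE'$ for the integral over $\calG_N$ with respect to $\PP_N$, and
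\[
\tau=\tau_N(r),\qquad\htau=\htau_N(r),\qquad\calE=\EE'[1+\htau].
\]

The function $\htau_N$ is increasing on $(0,1/2)$. Define $\bar r_N$ in this interval by $\htau_N(\bar r_N)=1$, and put $\theta=\log(\bar r_N/r)$. Then $\bar r_N\to0$. From \eqref{eq:energy} and the remark after \eqref{eq:tau}, we have
\begin{equation}
T-c_N=\theta+o(1),\qquad\htau_N(\bar r_Ne^{-t})\to e^{-(m-2)t}\ \mbox{ locally uniformly in }t,
\label{eq:theta}
\end{equation}
where $c_N=R_*+\int U\omega_*-\log\bar r_N$ is deterministic.

Let $X^{i,x}$ denote $X$ with $x_i$ replaced by $x$. If $X$ has law $\PP_N$ and $x$ is then drawn from $\varpi_i$, the configuration $X^{i,x}$ again has law $\PP_N$. For uniformly bounded functions $f_i$ this gives
\begin{equation}
\EE'\sum_if_i(X)=\EE'\sum_i\int_{\{X^{i,x}\in\calG_N\}}f_i(X^{i,x})\,\varpi_i(x)\,dx+O(N^{-1}).
\label{eq:resample}
\end{equation}
For a bounded integrand, the restriction on $x$ can be lifted with the same error. When $X$ and $X^{i,x}$ both lie in $\calG_N$, their empirical measures differ by $O(1/N)$ and both rescale to $\mu_*$. Hence their centers and scales satisfy
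\begin{equation}
d(\xi,\xi')+|r-r'|=o(r).
\label{eq:stable}
\end{equation}

\begin{lem}\label{lem:q}
On $\calG_N$ we have
\begin{equation}
Nr^2+N\Big(\frac1N\sum_i\int d(x,\xi)\varpi_i\Big)^2\le C\htau.
\label{eq:first-moment}
\end{equation}
For fixed $M\ge1$, the quantity $q_M=\frac1N\sum_i(d_i-Mr)^+$ satisfies
\[
\EE'[Nq_M^2]\le(C/M+o(1))\,\calE,
\]
with $C$ independent of $M$.
\end{lem}

\begin{proof}
Put $\bar q=\frac1N\sum_i\int_{d(x,\xi)>Mr/2}d(x,\xi)\varpi_i$. In case (A), choose $\kappa$ with
\[
(m-2)/2<\kappa<\min\{1,m-2\}.
\]
Then $\int d(x,\xi)\varpi_i\le Cr^\kappa$ by \eqref{eq:tail}, and $Nr^{2\kappa}=o(\tau)$ by \eqref{eq:tau}. In cases (B) and (C), \eqref{eq:tail} gives $\int d(x,\xi)\varpi_i\le Cr$ and $\bar q\le Cr/M$, while $Nr^2\le C\tau$. In all cases we obtain \eqref{eq:first-moment} and
\begin{equation}
N\bar q\,(\bar q+2r)\le(C/M+o(1))\,\htau.
\label{eq:qbar}
\end{equation}

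We apply \eqref{eq:resample} to $f_i=(d_i-Mr)^+q_M$. By \eqref{eq:stable},
\[
f_i(X^{i,x})\le{\bf 1}_{\{d(x,\xi)>Mr/2\}}\,d(x,\xi)\,\big(q_M+r+d(x,\xi)/N\big).
\]
Since $\int d(x,\xi)^2\varpi_i\to0$, it follows that
\[
\EE'[Nq_M^2]\le\EE'[N\bar q\,(q_M+r)]+o(1).
\]
Now use $2\bar qq_M\le\bar q^2+q_M^2$ and \eqref{eq:qbar}.
\end{proof}

The next lemma is the $N$-body Pohozaev identity.

\begin{lem}\label{lem:poh}
The function $D$ is continuous on $\calM$. If $b\in C^\infty(\bar\Omega)$, and if $\phi\in C^\infty(\R)$ has a compactly supported derivative, then
\begin{equation}
\EE'\Big[b(p_N)\Big\{\big(2s+(m-2)D(p_N)\htau\big)\phi(\theta)-\phi'(\theta)\Big\}\Big]=o(\calE).
\label{eq:poh}
\end{equation}
\end{lem}

\begin{proof}
By a partition of unity near $\calM$, we may assume that $b$ has compact support in the part $\{|z|<1/2\}$ of an isothermal chart $\{|z|<3\}\subset\subset\Omega$. On a planar domain we take the chart affine. Write $dx=e^{\varphi}dz$, and identify points of the chart with their coordinates. Fix $\chi\in C_c^\infty(\{|z|<2\})$ with $0\le\chi\le1$ and $\chi=1$ on $\{|z|\le1\}$. The proof has five steps.

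{\it Step 1}. For $|\zeta|<1/2$, put $w=z-\zeta$ and define a vector field on $\Omega$ by
\[
Y_\zeta=\chi(z)\big(w-\tfrac12\varphi_z(\zeta)w^2\big).
\]
The quadratic term is chosen so that the Riemannian divergence satisfies $\dv Y_\zeta=2+O(|w|^2)$. Let
\[
\calB(x,x')=Y_\zeta(x)\cdot\nabla_xg(x,x')+Y_\zeta(x')\cdot\nabla_{x'}g(x,x').
\]
In the chart, $g=-\log|z-z'|+g_0(z,z')$ with $g_0$ smooth, and $R(\zeta)=g_0(\zeta,\zeta)+\varphi(\zeta)/2$. The logarithm contributes $-\re\frac{Y_\zeta(z)-Y_\zeta(z')}{z-z'}$ to $\calB$. Hence $\calB$ is bounded, it is smooth when $|z|,|z'|<1$, and $\calB(\zeta,\zeta)=-1$. The function
\[
\beta(x)=1+\calB(x,\zeta)=1+Y_\zeta\cdot\nabla_xg(x,\zeta)
\]
is smooth in $(x,\zeta)$, and $\beta=\re(R_z(\zeta)w)+O(|w|^2)$.

We decompose
\begin{equation}
\calB(x,x')=-1+\beta(x)+\beta(x')+\calB_0(x,x').
\label{eq:B}
\end{equation}
The remainder $\calB_0$ vanishes when $x=\zeta$ or $x'=\zeta$. With $d_x=d(x,\zeta)$, Taylor's formula gives
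\begin{equation}
\calB_0(x,x')=\langle\chi w,\chi'w'\rangle_\zeta+O\big(d_xd_{x'}(d_x+d_{x'})\big),
\label{eq:B0}
\end{equation}
where $\langle\cdot,\cdot\rangle_\zeta$ is a bounded real bilinear form. If only one of the points is near $\zeta$, this follows from the Lipschitz continuity in that point. If neither is, it follows from boundedness.

Finally, let
\[
Q(a,x;\zeta)=\dv Y_\zeta-2+4a\big(\beta-\chi\re(R_z(\zeta)w)\big).
\]
This function is smooth and vanishes to second order at $x=\zeta$. In case (B) it is harmonic near $\zeta$. The derivative $\partial_\zeta Q$ also vanishes at $x=\zeta$, so
\begin{equation}
|Q(a,x;\zeta)-Q(a,x;\zeta')|\le C|\zeta-\zeta'|\big(d(x,\zeta)+|\zeta-\zeta'|\big).
\label{eq:Qlip}
\end{equation}

{\it Step 2}. Let $\zeta=p\in\calM$. Then $R_z(p)=0$, and therefore
\[
Q(\tfrac m4,\cdot\,;p)\Psi_p=(m-2)\Psi_p+\dv(\Psi_pY_p).
\]
Since $d(x,p)=e^{(\varphi(z)+\varphi(p))/4}|w|(1+O(|w|^2))$, we have $h(x,p)=R_*+O(|w|^2)$. Thus $\Psi_p=\eps^{-m}(1+O(\eps^2))$ on $\partial B(p,\eps)$. The flux of $Y_p$ through this circle is $2\pi\eps^2(1+O(\eps^2))$. Hence
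\begin{equation}
\int_{\Omega\setminus B(p,\eps)}Q(\tfrac m4,x;p)\Psi_p\,dx=(m-2)D_\eps(p)+O(\eps^{4-m}).
\label{eq:QD}
\end{equation}
In case (B) the error improves to $O(\eps^2)$, because $h(\cdot,p)$ is harmonic. In case (C) the left-hand side is $\frac\pi2\Delta_xQ(1,p;p)|\log\eps|+O(1)$. So in every case $D$ exists and is continuous on $\calM$, and Lemma \ref{lem:moment} gives
\begin{equation}
\sum_i\int Q(a_i,x;\xi)\varpi_i=\big((m-2)D(p_N)+o(1)\big)\htau
\label{eq:value}
\end{equation}
on $\calG_N$, whenever $\xi$ is close to $\supp b$.

{\it Step 3}. From now on $\zeta$ is the local center of vorticity:
\[
\sigma=\frac1N\sum_ia_i\chi(z_i),\qquad\zeta=\frac1{N\sigma}\sum_ia_i\chi(z_i)z_i.
\]
By definition,
\begin{equation}
\sum_ia_i\chi(z_i)(z_i-\zeta)=0.
\label{eq:center}
\end{equation}
Take a smooth function $\chi_0$ with $\chi_0=0$ on $(-\infty,1/4]$ and $\chi_0=1$ on $[1/2,\infty)$. Put
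\[
\tilde b=\chi_0(\sigma)b(\zeta),\qquad f=\tilde b\,\phi(T-c_N),\qquad V=(Y_\zeta(x_1),\dots,Y_\zeta(x_N)).
\]
The field $\tilde bV$ is smooth on $\Omega^N$. Its flow preserves $\Omega^N$ and the collision set, and $V\cdot\nabla T=N^{-2}\sum_{i\ne j}a_ia_j\calB(x_i,x_j)$ is bounded. We may therefore change variables by this flow in $\int\phi(T-c_N)W\,dX$ and differentiate under the integral sign. The result is
\begin{equation}
\EE\big[V\cdot\nabla f+f\,(\dv V+2NV\cdot\nabla T)\big]=0.
\label{eq:ibp}
\end{equation}
The integrand is $O(N)$, so replacing $\EE$ by $\EE'$ costs $o(1)$.

On $\calG_N$ we have $\tilde b=b(p_N)+o(1)$. On $\calG_N\cap\supp\tilde b$ we have $\zeta=\xi+o(1)$ and $\sigma\to1$, and all but $o(N)$ vortices are within $o(1)$ of $\zeta$. It follows that $V\cdot\nabla T=-1+o(1)$ and $V\cdot\nabla\tilde b=o(1)$. Thus
\begin{equation}
V\cdot\nabla f=-b(p_N)\phi'(\theta)+o(1).
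\label{eq:Vf}
\end{equation}
The Jacobian matrix $\partial\zeta/\partial z_i$ is always $O(1/N)$, and it equals $\frac{a_i}{N\sigma}{\rm Id}$ for $|z_i|<1$. Also $\partial_\zeta Y_\zeta=-{\rm Id}+O(|w|)$. Hence
\[
\dv V=\sum_i(\dv Y_\zeta)(x_i)-2+o(1).
\]
We add $2NV\cdot\nabla T$ and insert \eqref{eq:B}. The constant terms add up to $2s_N$, by \eqref{eq:sums}. Using also \eqref{eq:center} and $\frac1N\sum|\beta(x_i)|=o(1)$, we obtain
\begin{equation}
\dv V+2NV\cdot\nabla T=2s+\sum_iQ(a_i,x_i;\zeta)+{\cal S}+o(1),
\label{eq:div}
\end{equation}
where ${\cal S}=\frac2N\sum_{i\ne j}a_ia_j\calB_0(x_i,x_j)$.

{\it Step 4}. We estimate the remainders on $\calG_N\cap\supp\tilde b$. Put
\[
\bar d_k=\frac1N\sum_id_i^k,\qquad e=|\zeta-\xi|.
\]
For fixed $M$ we have $\bar d_1\le q_1+r$ and $\bar d_2\le Cq_M+o(r)$. Next, up to a constant linear map, $\chi(z_i)(z_i-\xi)$ equals
\[
ry_i\min\{1,M/|y_i|\}+O\big((d_i-Mr)^++M^2r^2\big).
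\]
The first term has weighted mean $o(r)$, because $\mu_*$ is radial. So $e\le Cq_M+o(r)$. As $M$ is arbitrary, Lemma \ref{lem:q} gives
\begin{equation}
\EE'[N\bar d_1^2]=O(\calE),\qquad\EE'\big[|\tilde b|\,N(\bar d_2^2+e^2)\big]=o(\calE).
\label{eq:rem}
\end{equation}
By \eqref{eq:center}, the bilinear terms in \eqref{eq:B0} cancel in ${\cal S}$, except for the missing diagonal, which is $o(1)$. Therefore
\[
|{\cal S}|\le CN(\bar d_1+e)(\bar d_2+e)+o(1).
\]
By \eqref{eq:rem} and the Schwarz inequality, $\EE'[f{\cal S}]=o(\calE)$.

{\it Step 5}. It remains to treat the sum in \eqref{eq:div}. Define $\zeta^i$ and $f^i$ like $\zeta$ and $f$, but omit from $\sigma$, $\zeta$ and $T$ all terms that contain $x_i$. Then $|\zeta-\zeta^i|\le C/N$ wherever $f$ or $f^i$ is nonzero, and $|f-f^i|\le C(1+|u_i(x_i)|)/N$. By \eqref{eq:Qlip},
\begin{equation}
|fQ(a_i,x;\zeta)-f^iQ(a_i,x;\zeta^i)|\le\frac CN\big(1+|u_i(x_i)|\big)\Big(d(x,\xi)+\bar d_1+\frac1N\Big).
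\label{eq:cavity}
\end{equation}
Here we used $d(\zeta,\xi)\le C\bar d_1$. Moreover,
\[
|u_i(x_i)|\le C|\log r|+\frac CN\sum_{j\ne i}\log^+\frac r{d_{ij}}.
\]
Take $x=x_i$ in \eqref{eq:cavity} and sum over $i$. The sum is $o(1)$ on $\calG_N$, by \eqref{eq:energy}, \eqref{eq:S1} and uniform integrability. The sum is also $o(1)$ if $x$ is integrated against $\varpi_i$, because $\int d(x,\xi)\varpi_i$ is bounded by a positive power of $r$.

Since $f^i$ and $\zeta^i$ do not depend on $x_i$, we have exactly
\[
\EE\big[f^iQ(a_i,x_i;\zeta^i)\big]=\EE\Big[f^i\int Q(a_i,x;\zeta^i)\varpi_i\Big].
\]
Consequently,
\[
\EE'\Big[f\sum_iQ(a_i,x_i;\zeta)\Big]=\EE'\Big[f\sum_i\int Q(a_i,x;\zeta)\varpi_i\Big]+o(1).
\]
On the right-hand side we replace $\zeta$ by $\xi$. By \eqref{eq:Qlip}, \eqref{eq:first-moment} and \eqref{eq:rem}, the error is $o(\calE)$. Now \eqref{eq:poh} follows from \eqref{eq:value} and \eqref{eq:ibp}--\eqref{eq:div}.
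\end{proof}

\noindent\underline{\it Proof of Theorem \ref{thm:main} (ii):} Take $b=\phi=1$ in \eqref{eq:poh}. Since $\max_\calM D<0$, we obtain $\calE=O(1)$. By \eqref{eq:theta} and the monotonicity of $\htau_N$,
\[
\limsup_N\PP_N(\theta\le-M)\le Ce^{-(m-2)M}.
\]
Next take $b=1$ and $\phi$ such that $\phi=0$ on $(-\infty,M]$, $\phi=1$ on $[2M,\infty)$, and $0\le\phi'\le2/M$. Then
\[
2s\limsup_N\PP_N(\theta\ge2M)\le2/M+Ce^{-(m-2)M}.
\]
So the laws of $(p_N,\theta)$ are tight.

Consider any limit law, and pass to the limit in \eqref{eq:poh} with $\phi\in C_c^\infty(\R)$. For almost every $p$, the conditional law $\Pi_p$ of $\theta$ satisfies
\[
\Pi_p'=-\big(2s+(m-2)D(p)e^{-(m-2)\theta}\big)\Pi_p
\]
in the sense of distributions. Hence $\Pi_p$ is proportional to
\[
\exp\big(-2s\theta-|D(p)|e^{-(m-2)\theta}\big)d\theta.
\]
Under this law, $|D(p)|e^{-(m-2)\theta}$ has the Gamma law with parameter $2s/(m-2)$, whatever $p$ is. By \eqref{eq:theta}, this variable is the limit of $\gamma_N$. \qed

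\medskip
\noindent\underline{\it Proof of Theorem \ref{thm:main} (iii):} By (ii), we may assume that $\Theta$ has compact support in $\calM\times(0,\infty)$. Then $\tau$ is bounded wherever $\Theta=\Theta(p_N,\gamma_N)$ is nonzero. Let $k=0$ for $d(x,p)\le2\eta$, and let $n$ be the number of vortices with $d_i>\eta$. From \eqref{eq:resample} and \eqref{eq:tail} we get $\EE'n\le C\calE=O(1)$.

For $0\le t\le1$, put
\begin{gather*}
{\cal K}=\sum_ik(a_i,x_i,p_N),\qquad{\cal I}(t)=\tau\int_\Omega\big(1-e^{-tk(m/4,x,p_N)}\big)\Psi_{p_N},\\
\Theta_t=\Theta\,e^{{\cal I}(t)-{\cal I}(1)},\qquad{\cal A}(t)=\EE'[\Theta_te^{-t{\cal K}}].
\end{gather*}
We have to show that ${\cal A}(1)-{\cal A}(0)\to0$. The derivative
\[
{\cal A}'(t)=\EE'\big[\Theta_te^{-t{\cal K}}({\cal I}'(t)-{\cal K})\big]
\]
is bounded, so it suffices to prove ${\cal A}'(t)\to0$ for each $t$.

Apply \eqref{eq:resample} to $f_i=\Theta_te^{-t{\cal K}}k(a_i,x_i,p_N)$. By \eqref{eq:tail}, the $n$ indices with $d_i>\eta$ contribute $o(1)\,\EE'n$ to the right-hand side. For the other indices, \eqref{eq:stable} shows that passing to $X^{i,x}$ changes $p_N$ and $\Theta_t$ by $o(1)$, and changes ${\cal K}$ by $k(a_i,x,p_N)+o(1)(n+1)$. Hence, by \eqref{eq:vapor},
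\begin{align*}
\EE'[\Theta_te^{-t{\cal K}}{\cal K}]
&=\EE'\Big[\Theta_te^{-t{\cal K}}\sum_i\int(ke^{-tk})(a_i,x,p_N)\,\varpi_i\Big]+o(1)\\
&=\EE'[\Theta_te^{-t{\cal K}}{\cal I}'(t)]+o(1).
\end{align*}
This completes the proof of Theorem \ref{thm:main}. \qed

\medskip
\noindent\underline{\it Proof of Theorem \ref{thm:classical}:} Here $s_N\to s$, $m=4$, and $\tau=(1+o(1))Nr^2/\pi$. By Proposition \ref{pro:examples}, Theorem \ref{thm:main} applies with $p_N=p$. In (iii), we approximate a multiple of the indicator function of $\Omega\setminus B(p,t)$ from above and below by continuous functions. Integration against the Gamma law gives the stated generating function. In the unit disc, $\Psi_0=|x|^{-4}$ and $D(0)=-\pi$, and $z=0$ gives $t^{2s}$. \qed

\appendix

\section{Proof of Lemma \ref{lem:bubble}}\label{app:bubble}

Let $\mu$ be admissible for $F_0$. Move the part of each $\rho_a$ outside $\{|y|\le M\}$ to an adjacent annulus of unit area, and spread it uniformly there. Since $\log|y-y'|\le\ell(y)+\ell(y')$, the upper limit of $F_0$ along these measures as $M\to\infty$ is at most $F_0(\mu)$. If $\mu$ has compact support and $p\in\calM$, then its image $\mu_r$ under $y\mapsto p+ry$ satisfies $F(\mu_r)\to F_0(\mu)-2R_*$ as $r\to0$. Indeed, the terms $\pm2\log r$ cancel because $\int\omega=1$. This proves the inequality.

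Now let $\mu$ be a minimizer, and $U=-\log|\cdot|*\omega$. Since $\omega\in L\log L$ has a finite logarithmic moment, $U$ is continuous and $U=-(1+o(1))\log|y|$ at infinity. As $4a\ge m>2$, the densities in \eqref{eq:bubble} are admissible. The kernel $\log|y-y'|$ is negative definite on functions of mean zero. Hence every admissible $\mu'$ satisfies
\[
F_0(\mu')\le H(\mu')-4\int aU\,d\mu'+2\int U\omega,
\]
with equality for $\mu'=\mu$. So $\mu$ minimizes the right-hand side, which gives $\rho_a=e^{4aU}/\int e^{4aU}$.

All $\rho_a$ are increasing functions of $U$. Replacing them by their symmetric decreasing rearrangements therefore preserves $H$ and replaces $\omega$ by its rearrangement. By the strict Riesz inequality for the logarithmic kernel (see \cite{cl92} and \cite[Theorem 3.9]{ll}), this strictly lowers $\iint\log|y-y'|\,\omega\omega$, unless $\omega$ is a translate of its rearrangement. After a translation, $\omega$ and $U$ are thus radial. A dilation gives $U(0)=0$.

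For Liouville systems with finitely many components, entire solutions are studied in \cite{csw97,lz10}. Here uniqueness follows from displacement convexity \cite{mccann} in the variable $\log|y|$. Let $t_a:(0,1)\to\R$ be the quantile function of $\log|y|$ under $\rho_a$. It is an increasing $C^1$ diffeomorphism. By Newton's theorem,
\begin{align*}
F_0(\mu)={}&-\int\!\!\int_0^1\big(\log(2\pi t_a')+2t_a\big)\,du\,\tP(da)\\
&+2\iint aa'\int_0^1\!\!\int_0^1\max\{t_a(u),t_{a'}(u')\}\,du\,du'\,\tP(da)\tP(da').
\end{align*}
This expression is convex in $(t_a)$, and $-\log$ is strictly convex. The mean of the quantile functions of two radial minimizers defines an admissible measure. So the two minimizers have the same $t_a'$ for almost every $a$. For one such $a$, their densities $\rho_a$ are dilates of each other. Their potentials then agree up to that dilation and an additive constant, and the same dilation relates all their densities. The condition $U(0)=0$ makes it the identity. \qed

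\section{Proof of Proposition \ref{pro:examples}}

By Lemma \ref{lem:dual} and elliptic regularity, a minimizer of $J_{\bl}$ gives a minimizer $\mu=\mu_v$ of $F$ whose densities are bounded above and below. By Lemma \ref{lem:bubble},
\begin{equation}
F(\mu)\le\min F_0-2R_*.
\label{eq:min}
\end{equation}
In (i) and (ii) we may assume that the radius is $1$.

(i) By \eqref{eq:disc} and \eqref{eq:min}, $\mu$ would be a minimizer of $F_0$ with compact support. This contradicts \eqref{eq:bubble}. Also $\calM=\{0\}$ and $\Psi_0=|x|^{-m}$, so $D(0)=-2\pi/(m-2)$.

(ii) Here $g(x,x')=-\log|x-x'|+R_*$, with the chordal distance. Under stereographic projection from a pole $n$, we have $|x-x'|=|y-y'|\,j(x)j(x')$ and $dx=j^4dy$, where $j(x)=|x-n|/\sqrt2$. The projected measure $\mu^n$ therefore satisfies
\[
F(\mu)=F_0(\mu^n)-2R_*+4\int(a-1)\log j\,d\mu.
\]
The last term is continuous in $n$ and has mean zero over $n$, so it vanishes for some $n$. By \eqref{eq:min}, this $\mu^n$ minimizes $F_0$. All its densities are comparable to $|y|^{-4}$ at infinity. This contradicts \eqref{eq:bubble}, since $a$ takes more than one value. Finally, the area element in the chordal distance $t$ is $2\pi t\,dt$, so $D=-2^{3-m}\pi/(m-2)$.

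(iii) The curvature condition means that $D<0$ on $\calM$. In a global conformal coordinate $y$ with $dx=e^\varphi dy$, we have $g=-\log|y-y'|+k(y)+k(y')$ for some function $k$, and $R=2k+\varphi/2$. Hence $F(\mu)=F_0(\mu)-2\int R\,d\mu$. Since $\mu$ has a positive density, \eqref{eq:min} forces $\calM=\Omega$. Then $K_\Omega>4\pi/|\Omega|$ everywhere, which contradicts the Gauss-Bonnet formula.

(iv) Bartolucci and Lin \cite{bl14}, extending \cite{ccl03}, prove two facts for bounded $C^1$ domains and $\calP=\delta_1$. First, \eqref{eq:mf} has a solution at $\lambda=8\pi$ if and only if $D>0$ at some maximum point of $R$. Second, a critical point $p$ of $R$ with $D(p)\le0$ is the only maximum point. Together they give the claim. \qed

\end{document}
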